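# Uniform exactness of hyperbolic groups, finitely generated linear groups and mapping class groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ozawa proved that free groups are uniformly exact, and conjectured the same for torsion-free hyperbolic groups and for linear groups. We prove the conjecture for all hyperbolic groups and all finitely generated linear groups. Finite generation cannot be dropped in positive characteristic. We also prove that mapping class groups are uniformly exact, and that uniform exactness is preserved by arbitrary amalgamated free products, HNN extensions and relative hyperbolicity.

## 1. Introduction

A group $G$ is *exact* if for every finite $F\subset G$ and $\varepsilon>0$ there are a finite set $E\subset G$ and probability measures $\mu_x$ on $G$ such that
$$\operatorname{supp}\mu_x\subset xE,\qquad \|\mu_x-\mu_{xs}\|_1\le\varepsilon\qquad(x\in G,\ s\in F).\tag{1}$$
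Ozawa [Oz] calls $G$ *uniformly exact* if its ultrapower $G^{\mathcal U}$ acts amenably on $(\ell_\infty G)^{\mathcal U}$.

A *$d$-set* is a symmetric subset $F\ni1$ with $|F|\le d$. By [Oz, Theorem 30], $G$ is uniformly exact if and only if (1) can be achieved for every $d$-set $F$ with $|E|$ bounded in terms of $d$ and $\varepsilon$. (In the notation there, $\mu_x=x\eta^{x^{-1}}$.) A family of groups has a *common modulus* if one bound serves for all its members.

### Previous results

The main theorem of [Oz] is that free groups, and hence limit groups, are uniformly exact. Ozawa's method also covers torsion-free hyperbolic groups with "tame geometry at infinity", such as fundamental groups of closed real hyperbolic manifolds. He proves permanence under subgroups, extensions, free products, finite graph products and finite-index supergroups. He leaves amalgams and HNN extensions open, and states the following.

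**Conjecture** [Oz]. Torsion-free hyperbolic groups and linear groups are uniformly exact.

Breuillard and Jacobé de Naurois [BJ] have since used Ozawa's theorem to prove the one percent property for free groups. They also report an unpublished argument, obtained by Ozawa with ChatGPT, giving an explicit polynomial estimate for free groups. I know of no further progress on the conjecture.

### New results

**Theorem A.** Every hyperbolic group is uniformly exact. More generally, so is every finitely generated group that is hyperbolic relative to finitely many finitely generated uniformly exact subgroups.

**Theorem B.**

1. For each $n$, the discrete subgroups of $\mathrm{GL}_n(\mathbb R)$ have a common modulus.
2. For every finitely generated commutative ring $A$, the group $\mathrm{GL}_n(A)$ is uniformly exact. In particular, every finitely generated linear group over any field is uniformly exact.
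3. The linear group $\mathrm{SL}_2(\overline{\mathbb F}_p)$ is not uniformly exact.

**Theorem C.** If $G$ acts on a simplicial tree and the vertex stabilizers have a common modulus, then $G$ is uniformly exact. In particular, uniform exactness is preserved by amalgamated free products and HNN extensions over arbitrary subgroups.

**Theorem D.** The mapping class group of a closed orientable surface with finitely many punctures is uniformly exact.

Together with [Oz, Proposition D], these give the following.

**Corollary E.** Let $\varphi_i:\mathbf F_d\to\Gamma_i$ converge to $\varphi:\mathbf F_d\to\Gamma$ in the space of marked groups. Suppose that all $\Gamma_i$ embed in one group covered by Theorem A, B(2), C or D, or that all are discrete subgroups of one $\mathrm{GL}_n(\mathbb R)$. Then
$$\|\lambda_{\Gamma_i}(\varphi_i(f))\|\longrightarrow\|\lambda_\Gamma(\varphi(f))\|\qquad\text{for all }f\in\mathbb C\mathbf F_d.$$

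One case of the conjecture is **not** settled here: infinitely generated linear groups in characteristic zero, such as $\mathrm{GL}_n(\mathbb C)$.

### Method and credit

The difficulty is that the elements of $F$ may be arbitrarily long. We remove a small random set of edges from the Cayley graph, and then multiply each vertex on the right by one of boundedly many elements so that the remaining edges become short. Propositions 3.1 and 4.1 are the two versions of this reduction.

Several ingredients have precedents.

- Partitions are a standard way to express property A (see [El]), and Lemma 2.3 adapts the usual finite union argument (see [DG]).
- Lemma 2.4 is a finite form of the observation on systems of isometries that Ozawa takes from [GLP].
- Bounding the number of scales by a transcendence degree comes from [Gu] and [Oz].
- The use of valuations in Section 5 follows [AS] and [GHW].

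## 2. Random partitions

For a finite set $X\subset G$ and a $d$-set $F$, let $X_F$ be the graph on $X$ in which distinct $x,y$ are adjacent if $x^{-1}y\in F$. An *$\varepsilon$-partition* of a finite graph is a random partition of its vertices that separates the endpoints of each edge with probability at most $\varepsilon$. We use three elementary facts.

- Splitting parts into connected components cuts no further edge.
- Refining each part of an $\varepsilon$-partition by an $\varepsilon'$-partition gives an $(\varepsilon+\varepsilon')$-partition.
- Suppose $\phi$ changes by at most $C$ along edges, and $r$ is uniform in an interval of length at least $C/\varepsilon$. Then $\{\phi\le r\},\{\phi>r\}$ is an $\varepsilon$-partition.

Since $\varepsilon$ is arbitrary, a fixed multiple of $\varepsilon$ will always do in its place. "Bounded" means bounded in terms of $d$, $\varepsilon$ and the fixed ambient data, independently of $X$ and $F$.

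The first lemma is the standard correlated sampling construction (see [KT]).

**Lemma 2.1.** Let $f_x$, $x\in X$, be finitely many bounded probability densities on a finite measure space $I$. There are random labels $i_x\in I$ with $f_x(i_x)>0$ and $\Pr[i_x\ne i_y]\le\|f_x-f_y\|_1$.

*Proof.* Let $B$ bound the densities. Take a sequence of independent uniform points $(i,h)\in I\times[0,B]$. Let $i_x$ be the first coordinate of the first point with $h<f_x(i)$. The first point lying under $\max(f_x,f_y)$ fails to lie under $\min(f_x,f_y)$ with probability $\|f_x-f_y\|_1/\int\max(f_x,f_y)\le\|f_x-f_y\|_1$. ∎

**Lemma 2.2.** A family of groups has a common modulus if and only if for all $d,\varepsilon$ there is $M$ such that every graph $X_F$, with $F$ a $d$-set in a member of the family, has an $\varepsilon$-partition into parts of size at most $M$.

*Proof.* Given (1), apply Lemma 2.1 to the $\mu_x$ and partition by labels. The part with label $i$ lies in $iE^{-1}$.

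Conversely, we may assume the parts are connected. Let $\mu_x^X$ be the expectation of the uniform measure on the part containing $x$. It is supported in $xF^M$, and $\|\mu_x^X-\mu_y^X\|_1\le2\varepsilon$ for adjacent $x,y$. A pointwise cluster point as $X$ increases to $G$ gives (1), with $E=F^M$ and error $2\varepsilon$. ∎

Thus common moduli pass to subgroups. Also, since $E$ can be taken to be $F^M$, a family with a common modulus lies in one of Ozawa's classes $\mathcal{UE}(k)$, as needed for Corollary E.

**Lemma 2.3.** Let $\mathcal G,\mathcal H$ be families of groups, where $\mathcal H$ has a common modulus. Suppose that for all $d,\varepsilon$ there is $m$ such that every $X_F$ in a member of $\mathcal G$ has an $\varepsilon$-partition in which each part is covered by $m$ left cosets of subgroups isomorphic to members of $\mathcal H$. Then $\mathcal G$ has a common modulus.

*Proof.* It suffices to show that if $X$ itself is covered by $m$ such cosets, then $X_F$ has an $\varepsilon$-partition into parts of size bounded in terms of $d,\varepsilon,m$. We use induction on $m$. If $X\subset aH$, then $X_F\cong(a^{-1}X)_{F\cap H}$, and Lemma 2.2 applies.

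In general, let $X_1$ be the intersection of $X$ with the first coset. Put $k=\lceil1/\varepsilon\rceil$ and choose $r$ uniformly in $[0,k]$. Split $X$ into the $r$-neighbourhood $X'$ of $X_1$ in $X_F$ and its complement. The complement is covered by $m-1$ cosets.

For $x\in X'$ choose $\pi(x)\in X_1\cap xF^k$. The fibres of $\pi$ have size at most $d^k$, and adjacent points map to equal or adjacent points of $(X_1)_{F^{2k+1}}$. Pull back the partition of this graph given by the case $m=1$. ∎

The lemma recovers two permanence properties from [Oz]. Common moduli pass to supergroups of bounded index. They also pass to extensions, because the pullback of a partition of the quotient has parts covered by boundedly many cosets of the kernel.

Nilpotent groups of class at most $c$ have a common modulus. Indeed, push forward a Følner measure $\nu$ from the free nilpotent group of rank $d$ and class $c$, and put $\mu_x=x\nu$.

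**Lemma 2.4.** Let $u$ be a real function on a finite graph and let $D\subset\mathbb R$ be finite. Suppose that $u(y)\in\{u(x),-u(x)\}+D$ whenever $x,y$ are adjacent. Then there is an $\varepsilon$-partition on each part of which $u$ takes at most $2(2\lceil1/\varepsilon\rceil+1)^{|D|}$ values.

*Proof.* Put $k=\lceil1/\varepsilon\rceil$. Let $\nu$ be the law of $\sum_{a\in D}n_aa$, where the $n_a$ are independent and uniform in $\{-k,\dots,k\}$. Translation by $\pm a$, for $a\in D$, moves $\nu$ by at most $2/(2k+1)\le\varepsilon$ in $\ell_1$. Hence the measures
$$\mu_x=\tfrac12(\delta_{u(x)}+\delta_{-u(x)})*\nu$$
are $\varepsilon$-close at adjacent vertices. Apply Lemma 2.1. On the part with label $i$, the values of $u$ lie in $\pm(i-\operatorname{supp}\nu)$. ∎

**Lemma 2.5.** Let $G$ be exact and $S\subset G$ finite. Suppose $b:X\to G$ takes at most $M$ values, and $(xb_x)^{-1}yb_y\in S$ for every edge $xy$ of $X_F$. Then $X_F$ has an $\varepsilon$-partition into parts of size bounded in terms of $G,S,M,\varepsilon$.

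*Proof.* Take $E$ and $\mu$ as in (1) for $S$, and apply Lemma 2.1 to the measures $\mu_{xb_x}$. If $x$ has label $i$, then $x\in iE^{-1}b_x^{-1}$. So the parts have size at most $M|E|$. ∎

## 3. Actions on hyperbolic graphs

Regard a connected graph $Z$ as a geodesic space with edges of length one. Write $(a|b)_p$ for the Gromov product. If $Z$ is hyperbolic, there is $\delta\ge0$ with the following two properties [BH, III.H.1].

- **(H1)** $(a|c)_p\ge\min\{(a|b)_p,(b|c)_p\}-\delta$.
- **(H2)** For $0\le t\le(a|b)_p$, the points at distance $t$ from $p$ on any geodesics $[p,a]$ and $[p,b]$ are at most $\delta$ apart.

For a tree we take $\delta=0$. The next proposition assumes neither local finiteness nor properness.

**Proposition 3.1.** For all $d,\varepsilon,\delta$ there is $M$ with the following property. Let $G$ act by automorphisms on a graph $Z$ satisfying (H1) and (H2). Then every $X_F$ has an $\varepsilon$-partition such that each part $P$ carries a map $w:P\to Z$ taking at most $M$ values, with
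$$\operatorname{dist}(xw_x,yw_y)\le7\delta\qquad\text{for adjacent }x,y\in P.$$

*Proof.* Fix a vertex $o$. For $x,y\in G$ put
$$\beta(x)=\operatorname{dist}(o,xo),\qquad (x|y)=(xo|yo)_o,\qquad \tau(x)=\min_{s\in F}(x|xs).$$
These numbers lie in $\frac12\mathbb Z$, and $0\le\tau(x)\le\beta(x)$. For each $x$ fix a geodesic $\gamma_x:[0,\beta(x)]\to Z$ from $o$ to $xo$. We have
$$(o|xgo)_{xo}=\beta(x)-(x|xg).\tag{2}$$
If $\tau(y)=(y|ys)$, then (H1) gives $\min\{(x|y),(x|ys)\}\le\tau(y)+\delta$. Therefore
$$y\in xF^j\quad\Longrightarrow\quad (x|xg)\le\tau(y)+\delta\ \text{ for some }g\in F^{j+1}.\tag{3}$$

**Step 1: choosing heights.** We construct a $3\varepsilon$-partition and a function $t$ on each part such that, for a bounded integer $K$:

- (a) $t(x)\le\tau(x)$, and $t(x)=\tau(y)$ for some $y\in xF^K$;
- (b) $|t(x)-t(y)|\le2\delta$ for adjacent $x,y$ in the same part.

Put $k=\lceil1/\varepsilon\rceil$. Call $x\in X$ *low* if $\tau\ge\tau(x)-2\delta$ on $xF^{2k+1}$. Choose $r$ uniformly in $[0,k]$. Split $X$ into the $r$-neighbourhood $X'$ of the low points in $X_F$ and its complement $X''$.

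On $X'$ put $t(x)=\min_{xF^k}\tau$. Let $x,y\in X'$ be adjacent, and let $x_0\in xF^k$ be low. Since $yF^k\subset x_0F^{2k+1}$,
$$t(y)\ge\tau(x_0)-2\delta\ge t(x)-2\delta.$$
By symmetry, (b) holds on $X'$.

Now let $x\in X''$. As $x$ is not low, (3) gives $g\in F^{2k+2}$ with $(x|xg)<\tau(x)-\delta$. For $s\in F$ consider
$$A=(o|xso)_{xo},\qquad B=(o|xgo)_{xo},\qquad C=(xso|xgo)_{xo}=(s|g).$$
By (2), $B>A+\delta$. The inequalities $C\ge\min(A,B)-\delta$ and $A\ge\min(B,C)-\delta$ then give $|A-C|\le\delta$. Thus, for every $s\in F$, the number $A=\beta(x)-(x|xs)$ belongs to
$$D=\{a\in\tfrac12\mathbb Z:\ |a-(s'|g')|\le\delta\text{ for some }s'\in F,\ g'\in F^{2k+2}\}.$$
The set $D$ has bounded size. For adjacent $x,y\in X''$, it contains all four numbers
$$\beta(x)-\tau(x),\quad\beta(x)-(x|y),\quad\beta(y)-(x|y),\quad\beta(y)-\tau(y).$$
Hence $\tau(y)-\tau(x)\in D-D+D-D$. By Lemma 2.4, $X''_F$ has an $\varepsilon$-partition on each part $P$ of which $\tau$ takes at most $M_1$ values, with $M_1$ bounded.

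Let $\tau_j(x)$ be the minimum of $\tau$ on the ball of radius $j$ about $x$ in the graph $P_F$. The non-increasing sequence $(\tau_j(x))_j$ drops fewer than $M_1$ times. For adjacent $x,y\in P$ and $j\ge1$,
$$\tau_{j+1}(x)\le\tau_j(y)\le\tau_{j-1}(x).$$
So $\tau_j(x)\ne\tau_j(y)$ for at most $2M_1$ values of $j\ge1$. Choose $j$ uniformly in $\{1,\dots,J\}$, where $J=\lceil2M_1/\varepsilon\rceil$. Put $t=\tau_j$ and partition $P$ by the value of $t$. This is an $\varepsilon$-partition, and (a) and (b) hold with $K=\max(k,J)$.

**Step 2: choosing points.** By (a) and (3), there is $g_x\in F^{K+1}$ with $(x|xg_x)\le t(x)+\delta$. Put
$$t'(x)=\max\{t(x),(x|xg_x)\},\qquad u(x)=\beta(x)-t'(x),\qquad w_x=\gamma_{g_x}(u(x)).$$
By (2), $0\le u(x)\le(o|xg_xo)_{xo}\le\beta(g_x)$. So $w_x$ is defined, and (H2) at $xo$ shows that $xw_x$ is within $\delta$ of $\gamma_x(t'(x))$. It is therefore within $2\delta$ of $\gamma_x(t(x))$.

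Let $x,y$ be adjacent and in the same part. By (a), both $t(x)$ and $t(y)$ are at most $(x|y)$. By (b) and (H2), the points $\gamma_x(t(x))$ and $\gamma_y(t(y))$ are within $3\delta$. Hence $\operatorname{dist}(xw_x,yw_y)\le7\delta$.

**Step 3: bounding the number of values.** Let $x$ and $y=xs$ be adjacent and in the same part, and write $g=g_x$. Since $u(y)=\operatorname{dist}(yo,yw_y)$, Step 2 shows that $u(y)$ is within $7\delta$ of $\operatorname{dist}(so,w_x)$.

If $u(x)\le(s|g)$, then (H2) at $o$ shows that $\operatorname{dist}(so,w_x)$ is within $\delta$ of $\beta(s)-u(x)$. Otherwise, (H2) at $go$ shows that it is within $\delta$ of $u(x)+\beta(s)-2(s|g)$.

Thus $u(y)\in\{u(x),-u(x)\}+D'$. Here $D'$ consists of the elements of $\frac12\mathbb Z$ within $8\delta$ of some $\beta(s)$ or $\beta(s)-2(s|g)$, with $s\in F$ and $g\in F^{K+1}$. This set has bounded size. By Lemma 2.4, a further $\varepsilon$-partition makes $u$ take boundedly many values on each part. The same is then true of $w_x=\gamma_{g_x}(u(x))$. ∎

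### Proof of Theorem C

Apply Proposition 3.1 with $\delta=0$ and make the parts connected. Then $xw_x$ is constant on each part. So each part is covered by $M$ left cosets of stabilizers of points of the tree. Such a stabilizer has a subgroup of index at most two that fixes a vertex. Hence these stabilizers have a common modulus, and Lemma 2.3 applies. For amalgams and HNN extensions, use the Bass–Serre tree. ∎

### Proof of Theorem A

We use two known facts.

First, a finitely generated group that is hyperbolic relative to exact subgroups is exact ([Oz06], [DG]; see [Ad] for hyperbolic groups).

Second, such a group $G$ acts on its cusped graph $Z$, which is locally finite and hyperbolic [GM]. This graph is obtained from a Cayley graph by attaching a combinatorial horoball to each peripheral coset. The stabilizer of a horoball is a conjugate of a peripheral subgroup. The *depth* $\operatorname{dist}(z,G)$ is $G$-invariant, and a path that stays at depth greater than $1$ stays in one horoball. For a hyperbolic group, $Z$ is just a Cayley graph.

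Let $P$ and $w$ be given by Proposition 3.1. The depth of $w_x$ equals that of $xw_x$, so it changes by at most $7\delta$ along edges of $P_F$. Choose $r$ uniformly in $[7\delta+1,R]$, where $R=(7\delta+1)(1+1/\varepsilon)$. Split $P$ according to whether the depth of $w_x$ exceeds $r$.

On a connected component of the deep part, all the points $xw_x$ lie in one horoball. As $w$ takes at most $M$ values, the component is covered by $M$ left cosets of conjugates of peripheral subgroups.

On the shallow part, choose $b_x\in G$ within distance $R$ of $w_x$, depending only on $w_x$. For adjacent $x,y$, the element $(xb_x)^{-1}yb_y$ lies in
$$S=\{g\in G:\operatorname{dist}(1,g)\le2R+7\delta\}.$$
This set is finite and independent of $X$ and $F$. Lemma 2.5 gives an $\varepsilon$-partition of the shallow part into sets of bounded size.

Now apply Lemma 2.3, with $\mathcal H$ consisting of the peripheral subgroups and the trivial group. ∎

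### Proof of Theorem D

Spheres with at most four punctures and tori with at most one puncture have finite or virtually free mapping class groups. In the other cases, the mapping class group has a finite-index subgroup $G$ with the following properties.

- $G$ is exact [Ha], [Ki].
- $G$ acts isometrically on geodesic hyperbolic spaces $Z_1,\dots,Z_m$ so that an orbit map $g\mapsto go$ into $Z=\prod Z_j$, with the sum metric, is a quasi-isometric embedding [BBF]. We may take the $Z_j$ to be graphs, by joining points at distance at most one.
- $G$ acts metrically properly and coboundedly by isometries on an injective metric space $Y$ [HHP].

We also use a result of Lang [La, Propositions 3.1 and 3.7]. Let $\Delta(Y)$ be the set of functions $f:Y\to\mathbb R$ satisfying $f(y)+f(y')\ge\operatorname{dist}(y,y')$. For injective $Y$ there is an $\operatorname{Isom}(Y)$-equivariant map $p:\Delta(Y)\to Y$ that is $1$-Lipschitz for the supremum distance.

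Fix $y_0\in Y$. Choose $C$ such that $\operatorname{dist}(gy_0,hy_0)\le C\operatorname{dist}(go,ho)+C$ for all $g,h\in G$. For $z\in Z$ put
$$f_z(y)=\inf_{g\in G}\big(C\operatorname{dist}(z,go)+C+\operatorname{dist}(gy_0,y)\big).$$
The triangle inequality gives $f_z\in\Delta(Y)$. The map $z\mapsto f_z$ is equivariant and $C$-Lipschitz. Hence so is $\Psi:Z\to Y$, defined by $\Psi(z)=p(f_z)$.

Apply Proposition 3.1 to each $Z_j$, with a common $\delta$, and take the common refinement. On each part we get a map $w$ into $Z$, with boundedly many values, such that $\operatorname{dist}(xw_x,yw_y)\le7m\delta$ along edges.

Let $Gy_0$ be $R$-dense in $Y$. Choose $b_x\in G$, depending only on $w_x$, with $\operatorname{dist}(b_xy_0,\Psi(w_x))\le R$. Along edges,
$$\operatorname{dist}(xb_xy_0,yb_yy_0)\le7m\delta C+2R.$$
By properness, $(xb_x)^{-1}yb_y$ lies in a fixed finite set. Lemmas 2.5 and 2.2 show that $G$ is uniformly exact, and hence so is the mapping class group. ∎

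## 4. Matrices over a valued field

In this section $K$ is either $\mathbb R$ with its usual absolute value (the *real case*), or a field with a non-archimedean absolute value satisfying $|K^\times|=e^{\mathbb Z}$ (the *discrete case*). For $g\in\mathrm{GL}_n(K)$ put
$$\ell(g)=\log\max_{j,k}\{1,|g_{jk}|,|(g^{-1})_{jk}|\}.$$
In the discrete case, $\ell(g)=0$ means that $g\in\mathrm{GL}_n(O)$, where $O$ is the valuation ring. For a map $b$ from a subset of $\mathrm{GL}_n(K)$ to $\mathrm{GL}_n(K)$, write
$$c_b(x,y)=(xb_x)^{-1}yb_y.$$

**Proposition 4.1.** For all $K,n,d,\varepsilon$ there is $M$ with the following property. For every graph $X_F$ in $\mathrm{GL}_n(K)$ there is a random map $b:X\to\mathrm{GL}_n(K)$, taking at most $M$ values, for which each edge is bad with probability at most $\varepsilon$. Here an edge $xy$ is *bad* if $\ell(c_b(x,y))>M$ in the real case, and if $\ell(c_b(x,y))>0$ in the discrete case.

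### 4.1. Two lemmas

Let $\mathbf L$ be a field with a real-valued non-archimedean absolute value. It need not be complete or discretely valued. A *norm* on $\mathbf L^n$ will mean an ultrametric norm equivalent to the maximum norm.

Nonzero vectors $e_j$ are *orthogonal* for $N$ if $N(\sum a_je_j)=\max|a_j|N(e_j)$ for all scalars $a_j$. Let $r(N)$ be the largest size of an orthogonal family. Call the span of an orthogonal family of this size an *$N$-maximal subspace*.

Write $N(v+W)=\inf_{w\in W}N(v+w)$. For $\sigma>1$ define the norm
$$N^{W,\sigma}(v)=\max\{N(v),\ \sigma N(v+W)\}.$$

**Lemma 4.2.** Let $W,W'$ be $N$-maximal subspaces.

1. $r(N^{W,\sigma})\ge\min\{r(N)+1,n\}$ for every $\sigma>1$.
2. $N^{W,\sigma}=N^{W',\sigma}$ for all $\sigma>1$ sufficiently close to $1$.

*Proof.* We use the following observation, valid for any norm. Suppose $v\ne0$ and $N(v+W)=N(v)$. Then the ultrametric inequality gives $N(v+w)=\max\{N(v),N(w)\}$ for all $w\in W$. So $v$ can be added to any orthogonal basis of $W$.

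(1) If $W=\mathbf L^n$, the norm does not change. Otherwise $W$ is a proper closed subspace, being cut out by linear functionals. Translating a vector outside $W$ by an element of $W$, we find $v$ with $0<N(v)<\sigma N(v+W)$. Then, for all $w\in W$,
$$N^{W,\sigma}(v+w)\ge\sigma N(v+W)=N^{W,\sigma}(v).$$
Since $N^{W,\sigma}=N$ on $W$, the observation enlarges the orthogonal family.

(2) Let $(e_j)$ be an orthogonal basis of $W$. By maximality of $W'$ and the observation, $N(e_j+W')<N(e_j)$ for every $j$. By orthogonality there is then $\theta<1$ with $N(w+W')\le\theta N(w)$ for all $w\in W$.

To compute $N(v+W)$ it suffices to consider $w\in W$ with $N(v-w)\le N(v)$, and these satisfy $N(w)\le N(v)$. Writing $v=(v-w)+w$ gives
$$N(v+W')\le\max\{N(v+W),\theta N(v)\}.$$
Thus $N^{W',\sigma}\le N^{W,\sigma}$ when $\sigma\theta\le1$. Now exchange $W$ and $W'$. ∎

**Lemma 4.3.** Let $\Lambda\le\mathbb R$ be a countable subgroup. There is a sequence of jointly measurable random maps $\rho_i:\mathbb R\to\Lambda$ such that, whenever $t,t'\in\mathbb R$, $\lambda\in\Lambda$ and $t+\lambda\le t'$,
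$$\Pr[\rho_i(t)+\lambda\le\rho_i(t')]\to1.$$

*Proof.* If $\Lambda=0$, take $\rho_i=0$. If $\Lambda$ is infinite cyclic, round down to $\Lambda$.

Otherwise $\Lambda$ is dense. Let $(\Phi_i)$ be a Følner sequence in $\Lambda$, and let $D_i\ni0$ be finite sets increasing to $\Lambda$. Divide $\mathbb R$ into half-open intervals of a common length, smaller than $1/i$ and smaller than every gap of $\Phi_i+D_i$. In each interval $I$ fix a point $\lambda_I\in\Lambda$. Give the intervals independent uniform labels in $[0,1]$.

For $t\in\mathbb R$, let $\phi\in\Phi_i$ be the element for which the interval $I$ containing $t+\phi$ has the least label. Put $\rho_i(t)=\lambda_I-\phi$. Then $|\rho_i(t)-t|\le1/i$, which settles the case $t+\lambda<t'$.

Suppose $t'=t+\lambda$ and $\lambda\in D_i$. Distinct points of $(t+\Phi_i)\cup(t'+\Phi_i)$ lie in distinct intervals. The least label falls on a point common to both sets with probability
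$$\frac{|\Phi_i\cap(\Phi_i+\lambda)|}{|\Phi_i\cup(\Phi_i+\lambda)|}\to1.$$
In that event $\rho_i(t')=\rho_i(t)+\lambda$. ∎

### 4.2. Proof of Proposition 4.1

Suppose the proposition fails. For each $M=i$ take a counterexample $(X_i,F_i)$, and let $\mathcal E_i$ be its set of edges, oriented arbitrarily. Only finitely many sets of bad edges can occur. By the minimax theorem, there is a probability measure $\omega_i$ on $\mathcal E_i$ such that
$$\omega_i(\text{bad edges of }b)>\varepsilon\quad\text{for every }b\text{ with at most }i\text{ values}.\tag{4}$$

Take ultraproducts along a free ultrafilter $\mathcal U$. We obtain a field ${}^*K$ with absolute value in ${}^*\mathbb R$, subsets $X,F\subset\mathrm{GL}_n({}^*K)$, and an edge set $\mathcal E\subset X\times X$. The set $F$ is finite, and $x^{-1}y\in F$ for $(x,y)\in\mathcal E$. Let $L\subset{}^*K$ be the finitely generated field generated by the entries of the elements of $F$.

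A set or map is *internal* if it is an ultraproduct of sets or maps. We write $\operatorname{st}$ for the standard part of a finite element of ${}^*\mathbb R$. Give $\mathcal E$ and $X$ the $\sigma$-algebras generated by their internal subsets. By Loeb's construction [Lo], the $\omega_i$ define a countably additive probability measure $\omega$ on $\mathcal E$. Give $X$ the average of its two endpoint marginals. We use two standard facts:

- Standard parts of bounded internal functions are measurable.
- A measurable map into a countable set agrees, outside a set of arbitrarily small measure, with a map that has finitely many values and internal fibres.

A *gauge* is a map $b:X\to\mathrm{GL}_n(L)$ with finitely many values and internal fibres. For a gauge $b$, the map $c_b$ takes finitely many values on $\mathcal E$, all in $\mathrm{GL}_n(L)$.

**Claim.** Let $b$ be a gauge and $\mathcal E'\subset\mathcal E$ an internal set on which $\ell(c_b)\le T$, where $1\le T\in{}^*\mathbb R$. In the real case assume that $T$ is infinite. For every real $\eta>0$ there are a gauge $b'$ and an internal set $\mathcal E''\subset\mathcal E'$, with $\omega(\mathcal E'\setminus\mathcal E'')<\eta$, on which $\ell(c_{b'})/T$ is infinitesimal.

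*The claim implies the proposition.* Let $r$ be the transcendence degree of $L$ over its prime field. Start with $b=1$ and all edges. At stage $j$, let $T_j$ be the maximum of $\ell(c_b)$ on the remaining edges. Apply the claim with $T=T_j$ and $\eta=\varepsilon/(2r+2)$ as long as $T_j$ is infinite (real case) or positive (discrete case).

Each ratio $T_{j+1}/T_j$ is infinitesimal, and each positive $T_j$ equals $\log|a_j|$ for some $a_j\in L$. Those $a_j$ for which $T_j$ is infinite are algebraically independent over the prime field. Indeed, the absolute values of distinct monomials in them have infinite or infinitesimal ratio, so one term dominates in any nonzero polynomial. Hence at most $r$ of the $T_j$ are infinite. In the discrete case $T_j\in{}^*\mathbb Z$, so a finite positive $T_j$ is followed by $T_{j+1}=0$.

The process therefore stops after at most $r+1$ applications, having discarded edges of measure at most $\varepsilon/2$. The final gauge is an ultraproduct of maps on the $X_i$ with a fixed number of values. These contradict (4) for $\mathcal U$-almost all $i$.

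*Proof of the claim.* Let $\mathcal O$ be the valuation ring of all $a\in{}^*K$ such that $|a|\le e^{CT}$ for some $C\in\mathbb N$. On $\mathcal O$ put
$$|a|_T=\operatorname{st}(|a|^{1/T}).$$
This function is multiplicative. It is also ultrametric, because in the real case $\operatorname{st}(2^{1/T})=1$. It vanishes exactly on the maximal ideal, so it defines a real-valued absolute value on the residue field of $\mathcal O$.

The image $\mathbf L$ of $\mathcal O\cap L$ in this residue field is a countable subfield. Every element of $\mathrm{GL}_n(\mathbf L)$ lifts to $\mathrm{GL}_n(\mathcal O\cap L)$. On $\mathcal E'$, the matrix $c_b(x,y)$ has a reduction $c(x,y)\in\mathrm{GL}_n(\mathbf L)$.

It suffices to find a measurable map $h:X\to\mathrm{GL}_n(\mathbf L)$ such that, outside an arbitrarily small subset of $\mathcal E'$,
$$\text{all entries of }\big(h_x^{-1}c(x,y)h_y\big)^{\pm1}\text{ have }|\cdot|_T\le1.\tag{5}$$
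Indeed, approximate $h$ by a finitely valued map with internal fibres, lift its values to get $\tilde h$, and put $b'_x=b_x\tilde h_x$. The subset of $\mathcal E'$ where $\ell(c_{b'})/T$ is infinitesimal then has nearly full measure in $\mathcal E'$. It is internal because $c_{b'}$ takes finitely many values.

We construct $h$ in three steps. Each step discards an arbitrarily small set of edges.

**Step 1: compatible norms.** We find norms $N_x$ on $\mathbf L^n$, with $x\mapsto N_x(v)$ measurable for each $v$, such that on the remaining edges
$$N_x\circ c(x,y)=N_y.\tag{6}$$

Use operator norms for the Euclidean norm in the real case, and for the maximum norm in the discrete case. Take an internal Iwasawa decomposition $xb_x=u_xa_x\kappa_x$. Here $u_x$ is upper unitriangular, $a_x$ is diagonal, and $\kappa_x$ is an isometry. For $(x,y)\in\mathcal E'$, the upper triangular matrix
$$a_x^{-1}u_x^{-1}u_ya_y=\kappa_xc_b(x,y)\kappa_y^{-1}$$
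and its inverse have norm at most $e^{2T}$. Looking at diagonal entries gives $\big|\log|a_{x,j}|-\log|a_{y,j}|\big|\le2T$ for each $j$.

Fix $\varpi\in K$ with $|\varpi|=e$. Let $Q\in\mathbb N$ be large, and put $R=Q\lceil T\rceil$. For $\theta\in[0,R)$, define a diagonal matrix $a'_x$ by
$$a'_{x,j}=\varpi^{R\lfloor(\log|a_{x,j}|+\theta)/R\rfloor}.$$
Then $\|(a_x^{-1}a'_x)^{\pm1}\|\le e^R$. Averaging over $\theta$ in each factor of the ultraproduct, we can choose $\theta$ so that $a'_x=a'_y$ outside a subset of $\mathcal E'$ of measure at most $2n/Q$. Discard that subset.

On the remaining edges, $(a'_x)^{-1}u_x^{-1}u_ya'_y$ is upper unitriangular. It and its inverse have norm at most $e^{2R+2T}\le e^{4R}$. Put
$$\Delta=\operatorname{diag}(\varpi^{-4Rj})_{j=1}^n,\qquad p_x=u_xa'_x\Delta.$$
The conjugation $g\mapsto\Delta^{-1}g\Delta$ multiplies the $(j,k)$ entry by $\varpi^{4R(j-k)}$. Hence $\ell(p_x^{-1}p_y)=0$ on the remaining edges.

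The matrix $q_x=p_x^{-1}xb_x=\Delta^{-1}(a'_x)^{-1}a_x\kappa_x$ and its inverse have norm at most $e^{(4n+1)R}$. So $q_x\in\mathrm{GL}_n(\mathcal O)$. Let $\bar q_x$ be its reduction, and define
$$N_x(v)=\max_j|(\bar q_xv)_j|_T\qquad(v\in\mathbf L^n).$$
This is a measurable family of norms. We have $q_xc_b(x,y)=(p_x^{-1}p_y)q_y$, and the reduction of $p_x^{-1}p_y$ preserves the maximum norm. This proves (6).

**Step 2: orthogonal bases.** Enumerate the finite families of vectors in $\mathbf L^n$. Let $W_x$ be the span of the first orthogonal family of size $r(N_x)$. Since $\mathbf L$ is countable, both $W_x$ and $N_x^{W_x,\sigma}$ depend measurably on $x$.

If an edge satisfies (6), then $W_x$ and $c(x,y)W_y$ are both $N_x$-maximal. By Lemma 4.2(2), this edge also satisfies (6) for the norms $N_x^{W_x,\sigma}$, for all $\sigma$ close enough to $1$. By countable additivity, one value of $\sigma$ works outside an arbitrarily small set of edges.

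Discard that set and replace $N_x$ by $N_x^{W_x,\sigma}$. By Lemma 4.2(1), after $n$ repetitions every $N_x$ has an orthogonal basis.

**Step 3: rescaling the bases.** Choose measurably $f_x\in\mathrm{GL}_n(\mathbf L)$ whose columns are orthogonal for $N_x$. Let $\alpha_{x,j}$ be the logarithm of the norm of its $j$th column. For a remaining edge put $g=f_x^{-1}c(x,y)f_y$. By (6) and orthogonality,
$$\alpha_{x,j}+\log|g_{jk}|_T\le\alpha_{y,k},\qquad \alpha_{y,j}+\log|(g^{-1})_{jk}|_T\le\alpha_{x,k}\tag{7}$$
for all nonzero entries.

Apply Lemma 4.3 with $\Lambda=\log|\mathbf L^\times|_T$. Each edge imposes at most $2n^2$ inequalities. By dominated convergence and Fubini's theorem, there is a Borel map $\rho:\mathbb R\to\Lambda$ such that, outside an arbitrarily small set of edges, (7) remains true with every $\alpha$ replaced by $\rho(\alpha)$.

Choose measurably $z_{x,j}\in\mathbf L^\times$ with $\log|z_{x,j}|_T=\rho(\alpha_{x,j})$, and put $h_x=f_x\operatorname{diag}(z_{x,j}^{-1})$. The entries of $h_x^{-1}c(x,y)h_y$ and of its inverse are
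$$z_{x,j}g_{jk}z_{y,k}^{-1}\qquad\text{and}\qquad z_{y,j}(g^{-1})_{jk}z_{x,k}^{-1}.$$
So the rounded inequalities are exactly (5). This proves the claim and the proposition. ∎

## 5. Proof of Theorem B

### Part (1): discrete subgroups

We use Zassenhaus's theorem [Ra, Theorem 8.16]. There is an identity neighbourhood $\Omega\subset\mathrm{GL}_n(\mathbb R)$ such that, for every discrete subgroup $\Gamma$, the set $\Gamma\cap\Omega$ lies in a connected nilpotent Lie subgroup. In particular, it generates a nilpotent group of class at most $n^2$. Fix an open identity neighbourhood $U$ with $U^{-1}U\subset\Omega$.

Let $G\le\mathrm{GL}_n(\mathbb R)$ be discrete, and let $X_F$ be a graph in $G$. Take $M$ and the random map $b$ from Proposition 4.1. Let $B$ be the group of upper triangular matrices with positive diagonal. Write $xb_x=t_x\kappa_x$ with $t_x\in B$ and $\kappa_x\in\mathrm O(n)$. If the edge $xy$ is not bad, then $t_x^{-1}t_y$ lies in the compact set
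$$S=B\cap\mathrm O(n)\{\ell\le M\}\mathrm O(n).$$

The group $B$ is amenable. So it has a compact subset $\Phi$, of positive left Haar measure, with $|s\Phi\,\triangle\,\Phi|\le\varepsilon|\Phi|$ for all $s\in S$. Given $b$, apply Lemma 2.1 to the normalized indicator functions of the sets $t_x\Phi$, and partition by labels. Allowing for bad edges, this is a $2\varepsilon$-partition.

On the part with label $p$ we have $xb_x\in p\Phi^{-1}\mathrm O(n)$. Cover the compact set $\Phi^{-1}\mathrm O(n)$ by $m$ left translates of $U$, where $m$ depends only on $n,d,\varepsilon$. Each part is then covered by $mM$ sets of the form $G\cap gUa^{-1}$.

If $x,y$ lie in such a set, then $a^{-1}x^{-1}ya\in\Omega\cap a^{-1}Ga$. Since $a^{-1}Ga$ is discrete, the set lies in one left coset of a nilpotent subgroup of $G$ of class at most $n^2$. Lemma 2.3 completes the proof. ∎

### Part (2): finitely generated rings

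**Lemma 5.1.** Let $R$ be $\mathbb Z$ or $\mathbb F_p$, and let $K\supset R$ be a field. The subgroups $H\le\mathrm{GL}_n(K)$ all of whose elements have characteristic polynomial with coefficients in $R$ have a common modulus.

*Proof.* Put $\chi_j(g)=\operatorname{tr}(\wedge^jg)$ for $1\le j\le n$. These functions are $R$-valued on $H$. Let $V$ be the $R$-module of functions on $H$ spanned by their right translates $g\mapsto\chi_j(gh)$, for $h\in H$.

Every member of $V$ is a $K$-linear function of $\pi(g)=(\wedge^jg)_j$, which lies in a vector space of dimension at most $N=4^n$. Choose at most $N$ elements of $H$ whose images span the linear span of $\pi(H)$. Evaluation at these elements embeds $V$ in $R^N$. So $V$ is free of rank at most $N$, and right translation gives a homomorphism $H\to\mathrm{GL}_N(R)$.

If $h$ is in the kernel, then $\chi_j(h)=\chi_j(1)$ for all $j$, so $h$ is unipotent. By Kolchin's theorem, the kernel is nilpotent of class at most $n$. The group $\mathrm{GL}_N(R)$ is finite if $R=\mathbb F_p$, and is uniformly exact by part (1) if $R=\mathbb Z$. The lemma follows because common moduli pass to subgroups and extensions. ∎

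Let $A$ be a finitely generated commutative ring. It has finitely many minimal primes $\mathfrak p$, and its nilradical is nilpotent. Hence the kernel of
$$\mathrm{GL}_n(A)\to\prod_{\mathfrak p}\mathrm{GL}_n(A/\mathfrak p)$$
is nilpotent, and we may assume that $A$ is a domain.

The fraction field of $A$ is a finite extension of $K=\operatorname{Frac}R[t_1,\dots,t_r]$, where $R$ is $\mathbb Z$ or $\mathbb F_p$. Let $A$ act on this extension by multiplication, and take a common denominator $f$ for the matrices of its generators. After increasing $n$, it suffices to treat
$$G=\mathrm{GL}_n(A_0),\qquad A_0=R[t_1,\dots,t_r][1/f].$$

Let $\Sigma$ be the finite set of discrete valuations of $K$ consisting of

- the valuations at the prime factors of $f$ in $R[t_1,\dots,t_r]$, and
- if $r\ge1$, the valuation given by minus the total degree.

Write $O_v$ for their valuation rings. By unique factorization,
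$$A_0\cap\bigcap_{v\in\Sigma}O_v=R.\tag{8}$$

Given a graph $X_F$ in $G$, apply Proposition 4.1 at each $v\in\Sigma$ to obtain random maps $b^v$. Partition $X$ by the tuple of cosets $\big(xb_x^v\mathrm{GL}_n(O_v)\big)_{v\in\Sigma}$. This is a $|\Sigma|\varepsilon$-partition.

The tuple $(b_x^v)_v$ takes boundedly many values. The points of one part at which it has a given value $(a_v)_v$ lie in one left coset of
$$H=G\cap\bigcap_{v\in\Sigma}a_v\mathrm{GL}_n(O_v)a_v^{-1}.$$
By (8), the characteristic polynomials of the elements of $H$ have coefficients in $R$. Lemmas 5.1 and 2.3 show that $G$ is uniformly exact.

Finally, a finitely generated linear group lies in $\mathrm{GL}_n(A)$, where $A$ is generated by the entries of its generators and their inverses. ∎

### Part (3): the counterexample

The group $G=\mathrm{SL}_2(\overline{\mathbb F}_p)$ is locally finite, hence amenable. A sequence in $\overline{\mathbb F}_p$ whose degrees tend to infinity defines an element $t$ of the ultrapower field that is transcendental over $\mathbb F_p$. Thus $G^{\mathcal U}$ contains $\mathrm{SL}_2(\mathbb F_p(t))$, which contains a non-abelian free group.

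So $G$ is not uniformly amenable. By [Oz, Corollary C(2)], an amenable group that is uniformly exact is uniformly amenable. Hence $G$ is not uniformly exact. ∎
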